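\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\hk}{\mathbin{\lrcorner}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Special Lagrangian cycles with fractal singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
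\begin{abstract}
We answer Almgren's question on Cantor singular sets for special Lagrangian cycles in almost Calabi--Yau manifolds. On the Fermat quintic threefold, a Cantor set of any dimension in $[0,1]$ occurs as the singular set of a special Lagrangian cycle, for K\"ahler metrics arbitrarily $C^\infty$ close to the Ricci-flat one. In every dimension $m\ge3$, every closed subset of an $(m-2)$-torus occurs, for K\"ahler metrics arbitrarily close to a flat one. The complex structure, the holomorphic volume form and the K\"ahler class stay fixed, and the cycles have connected regular sets. We also obtain associative and coassociative cycles with fractal singular sets for closed $G_2$-structures.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Almgren asked in \cite[Problem 5.4]{GMT} whether an area-minimizing current can be singular along a Cantor set, perhaps of fractional dimension. This paper treats the special Lagrangian case of his question.

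\medskip
\emph{Can the singular set of a special Lagrangian integral cycle be a fractal?}
\medskip

We work in almost Calabi--Yau manifolds $(X,\om,\Om)$, that is, K\"ahler manifolds with a nowhere vanishing holomorphic volume form. This is the setting of Joyce's theory of special Lagrangian singularities \cite{J2}.

The singular set of an area-minimizing $m$-current has dimension at most $m-2$ \cite{Alm} and is countably $(m-2)$-rectifiable \cite{DMS,KW}. For special Lagrangians one could hope for much more. When $m=2$ they are pseudoholomorphic curves, with isolated singularities. Special Lagrangian cones in $\C^3$ are singular along finitely many rays \cite{BR}. In the $U(1)$-invariant threefolds of \cite{J1}, the singular points are isolated or fill a segment.

Fractal singular sets are known for other minimal submanifolds. Simon \cite{Si} prescribed the singular set of a stable minimal hypersurface in a smooth metric, and Liu \cite{L4} showed that these hypersurfaces minimize area for suitable parameters. In higher codimension, Liu \cite{L1,L3} answered Almgren's question with calibrated immersions whose sheets meet in a fractal. The examples closest to our problem are those of \cite{L2,L3}. In \cite{L2} the singular set is a finite graph, and the calibration is a $GL(6,\R)$-twisted special Lagrangian form. In \cite{L3} the singular set can be a fractal subset of a graph, but the special Lagrangian form is exchanged for a different calibration along the fractal part.

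These constructions adapt the Riemannian metric to the submanifold, with no K\"ahler condition to respect. We show that a small change of K\"ahler potential is already enough.

\begin{thm}\label{quintic}
Let $X\subset\C\mathbb P^4$ be the Fermat quintic and $\om$ its Ricci-flat K\"ahler form in the hyperplane class. There are a holomorphic volume form $\Om$ and a smooth circle $N\subset X$ with the following property. For every Cantor set $K\subset N$ there are K\"ahler forms $\om_s\in[\om]$, converging smoothly to $\om$ as $s\to0$, and special Lagrangian cycles $T_s$ in $(X,\om_s,\Om)$ with connected regular sets and $\Sing T_s=K$.
\end{thm}
\begin{rem}
The singular set can therefore have any Hausdorff dimension in $[0,1]$. It can also have positive length and contain no arc. Three is the lowest dimension in which such examples are possible.
\end{rem}

Theorem \ref{quintic} is a case of the next result, which resolves a clean intersection everywhere except on a given closed set.

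\begin{thm}\label{main}
Let $(X,\om,\Om)$ be a compact almost Calabi--Yau manifold of complex dimension $m\ge3$. Assume that
\begin{itemize}
\item $L_1,L_2$ are closed connected embedded special Lagrangian submanifolds,
\item they intersect cleanly in an orientable manifold $N$ of dimension $m-2$,
\item $K\subset N$ is closed, and $N\setminus K$ has at least two components.
\end{itemize}
Then for all small $s>0$ there are $\varphi_s\in C^\infty(X)$ and an integral cycle $T_s$ with the following properties.
\begin{enumerate}
\item $\varphi_s$ vanishes to infinite order on $N$ and tends smoothly to $0$ as $s\to0$.
\item $T_s$ is special Lagrangian for $\Om$ and the K\"ahler form $\om_s=\om+dd^c\varphi_s$. It is homologous to $L_1+L_2$ and converges to $L_1+L_2$ as $s\to0$.
\item $\Sing T_s=K$. The regular set is connected and has multiplicity one. The tangent cone at each $y\in K$ is $T_yL_1+T_yL_2$.
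\item $T_s$ is not an immersed submanifold near any boundary point of $K$ in $N$.
\end{enumerate}
\end{thm}
\begin{rem}
We use two components of $N\setminus K$ to join $L_1$ to $L_2$ by necks of opposite signs, whose fluxes cancel. This is the analogue of the balancing condition for connected sums at transverse points in \cite{J2,Lee}.
\end{rem}

When $N$ has several components, the restriction on $K$ costs nothing.

\begin{thm}\label{torus}
Let $m\ge3$, and give $X=\C^m/(\Z+i\Z)^m$ its standard forms $\om,\Om$. Let $K$ be any closed subset of the subtorus $\{0\}\times\R^{m-2}/\Z^{m-2}$. There are K\"ahler forms $\om_s\in[\om]$ converging smoothly to $\om$, and special Lagrangian cycles $T_s$ in $(X,\om_s,\Om)$ with connected regular sets and $\Sing T_s=K$.
\end{thm}
\begin{rem}
For sums of two smooth tori in nearly flat Riemannian metrics, the corresponding statement about area-minimizers is in \cite{L3}.
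\end{rem}

Products with a circle give examples in $G_2$ geometry.

\begin{cor}\label{gtwo}
Let $X$ and $K$ be as in Theorem \ref{quintic}. On $S^1\times X$ there are closed $G_2$-structures, converging smoothly to a torsion-free one, which admit associative cycles with singular set $\{0\}\times K$. There are also such structures which admit coassociative cycles with singular set $S^1\times K$.
\end{cor}
\begin{rem}
Our potentials are only smooth. We do not settle the question for exactly Ricci-flat metrics, which are real analytic. See \cite{MP} for a discussion of singular sets in analytic metrics.
\end{rem}

\subsection{Sketch of the proof}
Normal to $N$, the union $L_1\cup L_2$ looks like $\{zw=0\}\subset\C^2$. We replace it by the Lawlor neck \cite{Law} $\{zw=a(y)\}$, where $a$ is a real function on $N$ that vanishes exactly on $K$, and to infinite order. The idea of opening necks of this kind and absorbing the error in the metric is Simon's \cite{Si}. Liu \cite{L1,L3} likewise encodes $K$ as the zero set of a small function.

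Two difficulties are specific to our setting. The necks become arbitrarily thin, so a smooth potential can absorb the error only if it is very small near $N$. Also, the equation $\im\Om|_T=0$ does not involve the K\"ahler form, so no potential can help with it.

We first solve both special Lagrangian equations to infinite order along $N$, by repeatedly inverting the Laplacian of a flat cylinder. We then solve $\im\Om|_T=0$ exactly. Near $N$ this is a transport equation. Away from $N$ it has one obstruction, which we remove by adjusting the sizes of the necks. Finally we choose a potential that makes the cycle Lagrangian. For compact smooth submanifolds, the freedom to do this is familiar from the work of Duval and Sibony \cite{DuS}.

\section{Basic notions and preliminaries}
\subsection{Special Lagrangian cycles}
Write $J$ for the complex structure and $d^c\varphi=-d\varphi\circ J$. An oriented real $m$-plane is \emph{special Lagrangian} if $\om$ and $\im\Om$ vanish on it and $\re\Om$ is positive on it. A \emph{special Lagrangian cycle} is an integral $m$-cycle almost all of whose oriented tangent planes are special Lagrangian. There is a unique metric conformal to the K\"ahler metric in which $\re\Om$ has comass one at every point. In that metric these cycles are calibrated, hence homologically area-minimizing \cite{HL,J2}.

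A point of the support of $T$ is regular if $T$ is a multiple of a smooth embedded submanifold near it. The other points of the support form $\Sing T$. The intersection $N=L_1\cap L_2$ is \emph{clean} if it is a submanifold and $TN=TL_1\cap TL_2$ along it.

Until the end of Section \ref{proof} we assume the hypotheses of Theorem \ref{main} and fix an orientation of $N$. Distances and exponential maps refer to the metric of $\om$. Since $\Om$ has type $(m,0)$,
\begin{equation}\label{Jv}
(Jv)\hk\im\Om=v\hk\re\Om .
\end{equation}

\subsection{Coordinates along the intersection}
We use Po\'zniak's normal form \cite[Section 3.4]{Po}. If two Lagrangians $L_1,L_2$ meet cleanly in a compact manifold $N$, and $E$ is the normal bundle of $N$ in $L_1$, then a neighborhood of $N$ is symplectomorphic to a neighborhood of $N$ in $T^*E$. The symplectomorphism takes $L_1$ to the zero section and $L_2$ to the conormal bundle of $N$.

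In coordinates $(z,w,y,\eta)\in\C\times\C\times\R^{m-2}\times\R^{m-2}$, give weight $1$ to the real components of $z,w$, weight $2$ to those of $\eta$, and weight $0$ to those of $y$. A differential has the weight of its coordinate. A form has \emph{weight at least $3$} if it is a sum of smooth functions times monomials, in the coordinates and their differentials, of total weight at least $3$.

\begin{lem}\label{normal}
There are a volume form $\mu$ on $N$, a Hermitian line bundle $E\to N$ with a unitary connection $D$, and $r\in(0,1)$, such that a neighborhood of $N$ is identified with
\[
\cU=\{(z,w,\eta)\in E\oplus E^*\oplus T^*N:\ |z|,|w|,|\eta|<3r\}
\]
and the following hold. Here $y$ denotes the point of $N$, and we use local unitary frames of $E$.
\begin{enumerate}
\item $L_1\cap\cU=\{w=0,\eta=0\}$ and $L_2\cap\cU=\{z=0,\eta=0\}$.
\item $\om=d\lambda$, where $\lambda=\re(w\,Dz)+\eta\cdot dy$.
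\item $\im\Om=\im(dw\wedge dz)\wedge\mu+R$, where $R$ has weight at least $3$ and pulls back to zero on $L_1$ and $L_2$.
\item $L_1\setminus N$ is oriented by $-d\log|z|\wedge d\arg z\wedge\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
For $y\in N$ let $F=(T_yN\oplus JT_yN)^\perp$. Then $T_yL_i=P_i\oplus T_yN$, where $P_1,P_2$ are transverse oriented Lagrangian planes in $F$. Choose the positive volume form $\mu$ so that, whenever $\mu(e_1,\dots,e_{m-2})=1$, the form $\Om_F=\Om(\cdot,\cdot,e_1,\dots,e_{m-2})$ equals $d\xi_1\wedge d\xi_2$ in some unitary coordinates $\xi_k=x_k+ix_k'$ on $F$. After a rotation in $SU(2)$, we have $P_1=\R^2$ with its usual orientation. On $F$,
\[
\om+i\im\Om_F=(dx_1-i\,dx_2)\wedge(dx'_1+i\,dx'_2).
\]
This is a complex volume form for a unique complex structure on $F$. It vanishes on $P_1$ and $P_2$, so these are complex lines, and it identifies $P_2$ with the complex dual of $P_1$.

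Give the normal bundle $E\cong P_1$ this complex structure. Choose a Hermitian metric and a unitary connection, and identify the complex dual with the real dual by taking real parts. The connection splits $T^*E$ as $E\oplus E^*\oplus T^*N$, with tautological form $\lambda$. The normal form now gives (1) and (2). By construction $\om+i\im\Om_F=dw\wedge dz$ on $F\cong(T_yL_1+T_yL_2)/T_yN$. On $P_1$ the coordinate $z$ is a complex multiple of $x_1-ix_2$, which gives (4).

A monomial $m$-form contains at most $m-2$ factors $dy_k$, so its weight is at least $2$. By Taylor's theorem, the part of $\im\Om$ of weight $2$ is $\im\Om_F\wedge\mu$. This part vanishes on $L_1$ and $L_2$, as does $\im\Om$. This proves (3).
\end{proof}

From now on we use a fixed finite collection of relatively compact charts on $N$ in which $\mu=dy_1\wedge\dots\wedge dy_{m-2}$ and $E$ has a unitary frame.

\subsection{The neck and its function classes}
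Embed $N$ in a Euclidean space, and let $\delta$ be the regularized distance to $K$ \cite[Chapter VI, Theorem 2]{St}. It is comparable to the distance to $K$, is smooth off $K$, and satisfies $|\pd^\gamma\delta|\le C_\gamma\delta^{1-|\gamma|}$. If $K$ is empty, take $\delta=1$.

Split $N\setminus K$ into disjoint nonempty open sets $U_+,U_-$. Let $h_\pm$ be a constant multiple of $e^{-1/\delta}$ on $U_\pm$ and zero elsewhere, normalized by $\int_Nh_\pm\mu=1$. Set
\[
a=s(h_+-\tau h_-),\qquad 0<s\le s_0,\quad \tfrac12\le\tau\le2,
\]
where $s_0$ is so small that $|a|<r^2/100$. Then $a$ is smooth, its zero set is $K$, and off $K$
\begin{equation}\label{loga}
|\pd^\gamma\log|a||\le C_{\gamma,\e}|a|^{-\e}\qquad\text{for all $\gamma$ and all }\e>0 .
\end{equation}
Here and below, \emph{constants are independent of $s$ and $\tau$}.

The model neck is the smooth $m$-manifold
\[
\Sigma=\{zw=a(y),\ \eta=0,\ 0<\rho<r\},\qquad \rho^2=|z|^2+|w|^2 .
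\]
Its fibers over $K$ are pairs of punctured discs. Let $\Sigma^*$ be the part over $N\setminus K$. It has coordinates $(t,\theta,y)$ given by
\[
z=|a|^{1/2}e^{t+i\theta},\qquad w=a/z,\qquad \rho^2=2|a|\cosh 2t .
\]
Thus $\rho$ is comparable to $|a|^{1/2}e^{|t|}$, and $|t|\le\frac12|\log|a||$. A change of unitary frame adds a function of $y$ to $\theta$. We write $dx=dt\wedge d\theta\wedge\mu$ and call $\{t=0\}$ the \emph{waist}.

\begin{defn}
Let $\ell\in\Z$. A family of smooth functions $f$ on $\Sigma^*$, indexed by $(s,\tau)$ and depending smoothly on $\tau$, belongs to $\cA^\ell$ if
\[
|\pd^\gamma_{t,\theta,y}f|\le C_{\gamma,\e}|a|^{-\e}\rho^\ell\qquad\text{for all $\gamma$ and all }\e>0 .
\]
Put $\cS^\ell=a\cA^\ell$ and $\cS^\infty=\bigcap_\ell\cS^\ell$. For maps and forms, we apply these definitions to the components.
\end{defn}

By \eqref{loga}, $f\in\cS^\ell$ means that every derivative of $f$ is $O(|a|^{1-\e}\rho^\ell)$ for every $\e>0$. The classes decrease as $\ell$ increases, and differentiation preserves them. Moreover
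\[
\cA^\ell\cA^{\ell'}\subset\cA^{\ell+\ell'},\qquad \cS^\ell\subset\cA^{\ell+2},\qquad t\in\cA^0,\qquad z,w\in\cA^1,\qquad \rho^\ell\in\cA^\ell .
\]
A compactly supported smooth function of finitely many elements of $\cA^0$ is again in $\cA^0$. Fix a smooth cutoff $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Then $\chi(\rho/r')\in\cA^0$, with constants independent of $r'>0$.

\begin{lem}\label{borel}
If $f_\ell\in\cS^\ell$ for $\ell\ge1$, there is $f\in\cS^1$ with $f-\sum_{\ell\le k}f_\ell\in\cS^{k+1}$ for all $k$.
\end{lem}
\begin{proof}
This is Borel's argument. Choose $r_\ell\to0$ so fast that all derivatives of $\chi(\rho/r_\ell)f_\ell$ of order at most $\ell$ are bounded by $2^{-\ell}|a|^{1-1/\ell}\rho^{\ell-1}$. Let $f$ be the locally finite sum of these functions. The terms with $\ell>k$ sum to an element of $\cS^{k+1}$, and $(1-\chi(\rho/r_\ell))f_\ell\in\cS^\infty$ for each $\ell$.
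\end{proof}

The coordinate $t$ degenerates over $K$, so we also use two ordinary charts. These are $(z,y)$ on $\{|z|>|w|/2\}$ and $(w,y)$ on $\{|w|>|z|/2\}$. Write $\nabla$ for derivatives in either one.

Call a family of submanifolds of $X\setminus N$ \emph{uniformly regular} if there is $c>0$ with the following property. About each point $p$ of each submanifold, its part in the ball of radius $c\dist(p,N)$, rescaled to unit size, is a single graph with uniform bounds in every $C^k$.

\begin{lem}\label{geometry}
\begin{enumerate}
\item Each $f\in\cS^\ell$ extends by zero to a smooth function on $\Sigma$, and $|\nabla^kf|\le C_{k,\e}|a|^{1-\e}\rho^{\ell-k}$.
\item Suppose $\iota:\Sigma\to X$ differs from the inclusion by an element of $\cS^0$. For small $s$, it is an embedding and $\dist(\iota,N)$ is comparable to $\rho$. It is uniformly Lipschitz in the two charts. Away from $\rho=r$ its image is uniformly regular.
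\end{enumerate}
\end{lem}
\begin{proof}
By symmetry we work in the first chart, where $\rho$ is comparable to $|z|$. Since $t=\log|z|-\frac12\log|a|$, the estimate in (1) follows from \eqref{loga} and the chain rule. As $a$ vanishes to infinite order on $K$, the extension is smooth.

By \eqref{loga}, $|a|^{1/2}$ is uniformly Lipschitz. Hence $|a|\le C\rho^2$ throughout a ball of radius $c\rho$ about a point of $\Sigma$. In such a ball $\Sigma$ is the graph $w=a(y)/z$, and \eqref{loga} gives $|\nabla^kw|\le C_k\rho^{1-k}$. This proves (2) for the inclusion. For a general $\iota$, part (1) gives
\[
\rho^{k-1}|\nabla^k(\iota-\mathrm{id})|\le C_k|a|^{3/4}/\rho\le C_ks^{1/4}\qquad(k\ge0).
\]
So $\iota$ is $C^k$ close to the inclusion at the scale $\rho$, and (2) follows.
\end{proof}

\subsection{The Laplacian on the neck}
\begin{lem}\label{laplace}
If $\ell\ge1$ and $g\in\cS^\ell$, there is $u\in\cS^\ell$ with $u_{tt}+u_{\theta\theta}-g\in\cS^\infty$.
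\end{lem}
\begin{proof}
Replace $g$ by $\chi(\rho/r)g$, which changes it by an element of $\cS^\infty$, and extend it by zero to all $t\in\R$. By a partition of unity in $t$ and the symmetry $t\mapsto-t$, we may assume that $g$ is supported in $t\ge-1$. The Laplacian of $\R\times S^1$ has the fundamental solution
\[
G(t,\theta)=\frac1{2\pi}\Bigg(\mathbf 1_{t>0}\sum_{|k|\le\ell}\frac{\sinh kt}{k}e^{ik\theta}-\sum_{|k|>\ell}\frac{e^{-|kt|}}{2|k|}e^{ik\theta}\Bigg),
\]
where the term $k=0$ means $t$. By Parseval's identity, $\|G(t,\cdot)\|_{L^1(S^1)}\le Ce^{\ell t}$ for all $t\in\R$.

Put $u=G*g$ on each fiber. Convolution commutes with rotations, so $u$ does not depend on the frame of $E$. It also commutes with $\pd_{t,\theta,y}$. Now $|\pd^\gamma g|\le C|a|^{1-\e+\ell/2}e^{\ell t}$, and $g$ is supported in an interval of length at most $C|\log|a||$. Therefore
\[
|\pd^\gamma u|\le C|\log|a||\,|a|^{1-\e+\ell/2}e^{\ell t}\le C|a|^{1-2\e}\rho^\ell .\qedhere
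\]
\end{proof}

\subsection{Correcting the phase on a fixed domain}
We use the following form of the Nash--Moser theorem \cite[Part III, Theorem 1.1.3]{Ham}. A smooth tame map between open subsets of tame Fr\'echet spaces is open if its derivative has a smooth tame family of right inverses. The smooth sections of a vector bundle over a compact manifold with boundary form a tame space. So do the sections vanishing to infinite order on the boundary. Nonlinear differential operators are smooth tame maps \cite[Part II, Sections 1.3 and 2.2]{Ham}.

The next lemma is an instance of Gromov's method for inducing exact forms \cite[Section 3.4.1]{Gr}.

\begin{lem}\label{outer}
Let $M\subset L_i$ be a compact connected domain with smooth boundary. Let $j_s:M\to X$ converge smoothly to the inclusion as $s\to0$. Assume that the forms $j_s^*\im\Om$ have integral zero and are supported in a fixed compact subset of the interior of $M$.

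Then for small $s$ there are maps $j_s':M\to X$ with $(j_s')^*\im\Om=0$. They agree with $j_s$ to infinite order on $\pd M$ and converge smoothly to the inclusion.
\end{lem}
\begin{proof}
The Poincar\'e lemma with compact supports gives $j_s^*\im\Om=d\gamma_s$, where $\gamma_s$ is supported in the interior of $M$ and tends smoothly to $0$. Since $\im\Om$ vanishes on $L_i$, it has a primitive $\beta$ near $L_i$.

For a small section $v$ of $TX|_M$, put $j_v=\exp v$. Consider
\[
\mathcal P(v_0,v,\xi)=\big(v_0,\ j_{v_0+v}^*\beta-j_{v_0}^*\beta+d\xi\big).
\]
Here $v_0$ is any small section, while the section $v$ and the $(m-2)$-form $\xi$ vanish to infinite order on $\pd M$. The second component takes values in the $(m-1)$-forms that vanish to infinite order on $\pd M$. With $j=j_{v_0+v}$, its derivative in $(v,\xi)$ is
\[
j^*(V\hk\im\Om)+d\big(j^*(V\hk\beta)+\dot\xi\big),
\]
where $V$ is the variation of $j$.

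Near the inclusion, $j^*\re\Om$ is a volume form. Given $\gamma$, define $Y$ by $Y\hk j^*\re\Om=\gamma$, and take $V=Jj_*Y$ and $\dot\xi=-j^*(V\hk\beta)$. By \eqref{Jv}, the derivative equals $\gamma$. Since $D\mathcal P$ is triangular, it has a family of right inverses given by differential operators. Hence $\mathcal P$ is open near $0$.

Write $j_s=j_{v_{0,s}}$. For small $s$ we can solve $\mathcal P(v_{0,s},v_s,\xi_s)=(v_{0,s},-\gamma_s)$ with $v_s\to0$. Applying $d$ shows that $j_s'=j_{v_{0,s}+v_s}$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
\subsection{Solving the equations to infinite order}
In this subsection, multiply $R$ by a cutoff supported in $\cU$ and equal to $1$ where $|z|,|w|,|\eta|\le2r$. The right side of Lemma \ref{normal}(3) is then defined on the whole bundle, and we still call it $\im\Om$. This lets us iterate without decreasing $s_0$. For small $s$, the final map lands where the cutoff equals $1$.

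Given a complex function $n\in\cS^1$ and a real function $f\in\cS^0$, put
\[
Z=z+n\bar w/\rho^2,\qquad W=w+n\bar z/\rho^2 .
\]
Then $Z-z$ and $W-w$ lie in $\cS^0$. On $\Sigma^*$ we have $\re(w\,Dz)=a\,dt+\frac12da$, because $a$ is real and $D$ is unitary. Hence $\re(W\,DZ)-df\in\cS^0$. With $D\theta=\im(Dz/z)$, decompose this form uniquely as
\[
\re(W\,DZ)-df=\alpha-\eta\cdot dy,\qquad \alpha=\alpha_1\,dt+\alpha_2\,D\theta .
\]
This defines $\eta\in\cS^0$ and a map $\iota=(Z,W,y,\eta)$. Define $\Theta$ by the second of the equations
\begin{equation}\label{errors}
\iota^*\lambda=df+\alpha,\qquad \iota^*\im\Om=\Theta\,dx .
\end{equation}
The two special Lagrangian equations hold if $\alpha$ and $\Theta$ vanish.

\begin{lem}\label{formal}
One can choose $n\in\cS^1$ and $f\in\cS^0$ so that $\alpha,\Theta\in\cS^\infty$.
\end{lem}
\begin{proof}
\emph{Step 1: the term $R$ is of lower order.} Consider two maps of the form $(Z,W,y,\eta)$ with $Z,W\in\cA^1$ and $\eta\in\cA^2$. Suppose their $(Z,W)$ components differ by $\cS^{\ell-1}$ and their $\eta$ components differ by $\cS^\ell$. We claim that the two pullbacks of $R$ differ by $\cS^{\ell+1}$.

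Expand the difference one factor at a time. A factor of weight $k\in\{1,2\}$ pulls back into $\cA^k$, and its two pullbacks differ by $\cS^{\ell-2+k}$. The total weight is at least $3$, so each resulting term lies in $\cS^{\ell+1}$. The two values of a smooth coefficient differ by $\cS^{\ell-1}$, and this difference is multiplied by an element of $\cA^3$. This proves the claim.

\emph{Step 2: the first approximation.} Take $n=0$ and $f=at$. Then $\alpha=0$ and $\eta\cdot dy=(t-\frac12)da$. Since $dw\wedge dz$ vanishes on each fiber of $\Sigma$, we have $\Theta\,dx=\iota^*R$.

On $\{t\ge0\}$, compare $\iota$ with the map $(z,0,y,0)$, which pulls $R$ back to zero. In this region $w=a/z$ satisfies the estimates of $\cS^{-1}$. Step 1 with $\ell=0$ shows that $\Theta$ satisfies those of $\cS^1$. On $\{t\le0\}$, compare with $(0,w,y,0)$ instead. Thus $\Theta\in\cS^1$.

\emph{Step 3: the linearization.} Let $\ell\ge1$. Replace an arbitrary pair $(n,f)\in\cS^1\times\cS^0$ by $(n+\nu,f+g)$, where $\nu=\nu_1+i\nu_2$ and $g$ lie in $\cS^\ell$. Then $(Z,W)$ changes by
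\[
(Q_1,Q_2)=\nu(\bar w,\bar z)/\rho^2\in\cS^{\ell-1},
\]
and $\eta$ changes by an element of $\cS^\ell$. On a fiber, $W\,dZ$ changes by
\[
Q_2\,dZ-Q_1\,dW+Q_2\,dQ_1+d(WQ_1).
\]
On the fiber we have $dz=z(dt+i\,d\theta)$ and $dw=-w(dt+i\,d\theta)$. Also $Z-z$, $W-w$ and $Q_1$ lie in $\cA^2$. So the change equals
\[
\nu(dt+i\,d\theta)+d(WQ_1)\pmod{\cS^{\ell+1}} .
\]
The real part determines the change in $\alpha$. By Step 1, the exterior derivative of the imaginary part determines the change in $\Theta$. With $u=g-\re(WQ_1)$, the new errors are, modulo $\cS^{\ell+1}$,
\begin{equation}\label{linear}
\alpha_1+\nu_1-u_t,\qquad \alpha_2-\nu_2-u_\theta,\qquad \Theta+\pd_t\nu_1-\pd_\theta\nu_2 .
\end{equation}

\emph{Step 4: iteration.} Suppose $\alpha,\Theta\in\cS^\ell$. By Lemma \ref{laplace}, choose $u\in\cS^\ell$ with
\[
u_{tt}+u_{\theta\theta}=\pd_t\alpha_1+\pd_\theta\alpha_2-\Theta\pmod{\cS^\infty}.
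\]
Put $\nu_1=u_t-\alpha_1$, $\nu_2=\alpha_2-u_\theta$ and $g=u+\re(WQ_1)$. By \eqref{linear}, the new errors lie in $\cS^{\ell+1}$.

Starting from Step 2, we obtain corrections in $\cS^\ell$ for every $\ell\ge1$. Sum them by Lemma \ref{borel}. The resulting pair differs by $\cS^{k+1}$ from the pair obtained after $k$ corrections. By Step 3, its errors lie in $\cS^{k+1}$ for every $k$.
\end{proof}

\subsection{Correcting the phase on the neck}
Fix $\iota$ and $f$ from Lemma \ref{formal}, and take $s$ small. By \eqref{errors} and Lemma \ref{geometry}, the forms $\om$ and $\im\Om$ have norm $O(s^{1/2})$ on the tangent planes of $\iota$. These planes are therefore uniformly close to special Lagrangian planes, up to orientation. The induced volume form is comparable to $\rho^2dx$. Thus
\[
\iota^*\re\Om=\Xi\,dx,\qquad \Xi\in\cA^2,\qquad |\Xi|\ge c\rho^2 .
\]

\begin{lem}\label{transport}
For small $s$ there is $\iota':\Sigma\to X$ such that $\iota'-\iota\in\cS^\infty$, $\iota'=\iota$ on the waist, and $(\iota')^*\im\Om=0$ where $\rho\le r/2$.
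\end{lem}
\begin{proof}
Let $e=\Xi^{-1}J\pd_t\iota$. Then $e\in\cA^{-1}$ and $|e|\le C/\rho$. For $x\in\Sigma^*$ and $|q|\le\rho$, put $\Phi(x,q)=\exp_{\iota(x)}(qe(x))$, and write
\[
\Phi^*\im\Om=\Theta_q\,dx+dq\wedge(Y_q\hk dx).
\]
We have $\Theta_0=\Theta$, and \eqref{Jv} gives $Y_0=\pd_t$. The form is closed, so $\pd_q\Theta_q=\operatorname{div}Y_q$, which vanishes at $q=0$. Therefore
\[
Y_q=\pd_t+qB,\qquad \Theta_q=\Theta+q^2A .
\]
By the chain rule, the derivatives of $A$ and $B$ of order $k$ in $(x,q)$ are $O(|a|^{-\e}\rho^{-c_k})$ for some exponents $c_k$.

We look for $\iota'(x)=\Phi(x,\psi(x))$. The equation is $\Theta_\psi+d\psi(Y_\psi)=0$. Write $x'=(\theta,y)$, let $\nabla'$ denote derivatives in $x'$, and split $B=B^t\pd_t+B'$. It suffices to solve
\begin{equation}\label{pde}
\pd_t\psi+\psi\,b(x,\psi)\cdot\nabla'\psi=g(x,\psi),\qquad \psi|_{t=0}=0,
\end{equation}
with $\psi\in\cS^\infty$, where
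\[
b=\frac{\chi(\rho/r)B'}{1+qB^t},\qquad g=-\frac{\chi(\rho/r)(\Theta+q^2A)}{1+qB^t}.
\]
Extend $b$ and $g$ by zero to all $t\in\R$.

Consider the characteristic equations for $(x',\psi,p)$, where $p$ stands for $\nabla'\psi$. Start at $t=0$ from $x'=(\theta_0,y_0)$, with $\psi=0$ and $p=0$. Put $a_0=|a(y_0)|$. Fix a large exponent $\ell_0$, depending only on $c_0$ and $c_1$. Work on an interval on which
\begin{equation}\label{boot}
|y-y_0|\le a_0^{1/8},\qquad |\psi|+|p|\le a_0^{1/2}\rho^{\ell_0}.
\end{equation}
For small $s$, \eqref{loga} gives $a_0/2\le|a(y)|\le2a_0$ there. So $\rho$ is comparable to $a_0^{1/2}e^{|t|}$, and the characteristic spends time at most $C|\log a_0|$ in the support of the cutoff. On that support $|\psi B^t|\le\frac12$.

Each term in the equations for $\psi$ and $p$ either contains $\Theta$ or $\nabla'\Theta$, or is at least quadratic in $(\psi,p)$. Since $\Theta\in\cS^\infty$ and $\ell_0$ is large, for small $s$ we get
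\[
|\dot x'|\le a_0^{1/4},\qquad |\dot\psi|+|\dot p|\le a_0^{1/4}(|\psi|+|p|)+C_{\ell,\e}a_0^{1-\e}\rho^\ell
\]
for all $\ell\ge1$ and $\e>0$. Gronwall's inequality gives
\[
|y-y_0|\le Ca_0^{1/4}|\log a_0|,\qquad |\psi|+|p|\le C_{\ell,\e}a_0^{1-\e}\rho^\ell .
\]
With $\ell=\ell_0$ and $\e=\frac14$, this strictly improves \eqref{boot} for small $s$. Hence the characteristics exist for all $t$ and satisfy these bounds.

Along a characteristic, the differential of $x'(0)\mapsto x'(t)$ solves a linear equation with coefficient $\nabla'(\psi b)$, expressed through $\psi$ and $p$. It is therefore invertible. The maps $x'(0)\mapsto x'(t)$ of the circle bundle over $N\setminus K$ change $|a|$ by at most a factor of $2$. They are thus proper local diffeomorphisms, properly homotopic to the identity, and hence diffeomorphisms. So the characteristics define a smooth solution of \eqref{pde}.

For $k\ge2$, differentiate \eqref{pde} $k$ times in $x'$. Along the characteristics, $(\nabla')^k\psi$ solves a linear equation with coefficient $O(a_0^{1/4})$. Each term of its source contains a derivative of $\Theta$, or a derivative of $\psi$ of order less than $k$, where order zero is allowed. By induction, the source is $O(a_0^{1-\e}\rho^\ell)$ for all $\ell$ and $\e$. Gronwall's inequality gives the same bound for $(\nabla')^k\psi$. The equation then bounds the derivatives involving $t$. Thus $\psi\in\cS^\infty$.

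Over $K$, the map $\iota'$ agrees to infinite order with the inclusion of $L_1$ or $L_2$. So the equation holds there as well.
\end{proof}

By \eqref{errors}, we still have
\begin{equation}\label{flat}
(\iota')^*\lambda-df\in\cS^\infty .
\end{equation}

\subsection{Gluing and balancing}
Form a manifold $S$ from the three pieces
\[
\Sigma\cap\{|z|,|w|<r/2\},\qquad L_1\setminus\{|z|\le r/8\},\qquad L_2\setminus\{|w|\le r/8\},
\]
identifying the overlaps through $(z,y)$ and $(w,y)$. The last two pieces are connected, since $N$ has codimension two in each $L_i$. The necks over $N\setminus K$ join them, so $S$ is connected.

On each overlap, $\iota'=\exp v$ for a vector field $v$ along $L_i$. By Lemma \ref{geometry}, $v$ and $f$ are $O(s^{1/2})$ there in every $C^k$. Cut both off in the collars $r/4\le|z|\le r/3$ and $r/4\le|w|\le r/3$. This gives a function $\tilde f$ on $S$ and an embedding $j_s:S\to X\setminus N$, which equals $\iota'$ inside the collars and the inclusion outside them.

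The form $\lambda$ vanishes on each $L_i$. So $j_s^*\lambda-d\tilde f$ extends by zero to a primitive of $j_s^*\om$ on $S$. Also
\[
j_s^*\im\Om=\sigma_1+\sigma_2,
\]
where $\sigma_i$ is supported in the collar in $L_i$.

Orient $S$ by the nowhere vanishing form $j_s^*\re\Om$. The Lipschitz bound in Lemma \ref{geometry} gives
\begin{equation}\label{area}
\mathcal H^m\big(j_s(S)\cap\{\dist(\cdot,N)<\e\}\big)\le C\e^2 .
\end{equation}
Apply Stokes' theorem with a cutoff that vanishes near $N$, equals $1$ at distance at least $\e$ from $N$, and has gradient $O(1/\e)$. Letting $\e\to0$ shows that $j_s(S)$ is an integral cycle. It differs from $L_1+L_2$ by a cycle in $\cU$. Since $\cU$ retracts onto $N$, we have $H_m(\cU;\Z)=0$. Hence $j_s(S)$ is homologous to $L_1+L_2$, and
\begin{equation}\label{sum}
\int\sigma_1+\int\sigma_2=0 .
\end{equation}

\begin{lem}\label{balance}
For every small $s$ there is $\tau\in[\frac12,2]$ with $\int\sigma_1=\int\sigma_2=0$.
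\end{lem}
\begin{proof}
Contracting $(w,\eta)$ linearly to zero gives a primitive $\beta$ of $\im\Om$ on $\cU$ that vanishes along $L_1$. The homotopy operator preserves weights, so
\[
\beta=\im(w\,dz)\wedge\mu+(\text{a form of weight at least }3).
\]
Let $S_1$ be the half of $S$ on the $L_1$ side of the waist. It is identified with $L_1\setminus(N\cup\{|z|^2<|a|\})$. By Lemma \ref{normal}(4), its boundary is oriented by $d\theta\wedge\mu$. Stokes' theorem, with the cutoff used after \eqref{area}, gives
\[
\int\sigma_1=\int_{S_1}j_s^*\im\Om=\int_{\{t=0\}}\iota^*\beta .
\]
On the waist $\rho^2=2|a|$. We have $\im(W\pd_\theta Z)-a\in\cS^1$, and the terms of weight at least $3$ pull back into $\cA^3$. Thus on the waist
\[
\iota^*\beta=\big(a+O(|a|^{5/4})\big)\,d\theta\wedge\mu ,
\]
and so
\[
\int\sigma_1=2\pi s(1-\tau)+O(s^{5/4}).
\]
The integral over the waist is continuous in $\tau$ by dominated convergence. For small $s$ it changes sign on $[\frac12,2]$, so it has a zero. Now use \eqref{sum}.
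\end{proof}

Fix such a $\tau$ for each $s$. Apply Lemma \ref{outer} on
\[
M_1=L_1\setminus\{|z|<r/6\},\qquad M_2=L_2\setminus\{|w|<r/6\},
\]
and keep $j_s$ elsewhere. We obtain a smooth map $j_s':S\to X\setminus N$ with
\[
(j_s')^*\im\Om=0 .
\]
The change tends smoothly to zero and takes place at a fixed positive distance from $N$. So for small $s$ the map $j_s'$ is an embedding, and the submanifolds $\Lambda_s=j_s'(S)$ are uniformly regular. Each $\Lambda_s$ is closed in $X\setminus N$, and its closure in $X$ is $\Lambda_s\cup K$. Its tangent planes are uniformly close to special Lagrangian planes. In particular they are uniformly totally real.

Join $j_s$ to $j_s'$ by the homotopy that scales the correcting vector field $v_s$ of Lemma \ref{outer}. The homotopy formula writes $(j_s')^*\om-j_s^*\om$ as the differential of a smooth $1$-form, which is supported in $M_1\cup M_2$ and tends smoothly to zero. Add this form to $j_s^*\lambda-d\tilde f$. We obtain a $1$-form $\hat\alpha_s$ on $\Lambda_s$ with $\om|_{\Lambda_s}=d\hat\alpha_s$. By \eqref{flat} and Lemma \ref{geometry},
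\begin{equation}\label{small}
\sup_{\Lambda_s}\ \dist(\cdot,N)^{-\ell}\,|\nabla^k\hat\alpha_s|\longrightarrow0\quad\text{as }s\to0,\qquad\text{for all }k,\ell .
\end{equation}
For each fixed small $s$, all these suprema are finite.

\subsection{The K\"ahler potential}
Take a Whitney cover of $X\setminus N$ by balls of bounded overlap, each of radius a small fixed multiple of its distance to $N$. Choose a subordinate partition of unity $\{\chi_B\}$ with the usual scale-invariant bounds.

Suppose a ball $B$ meets $\Lambda_s$. Rescale it to unit size. By uniform regularity, $\Lambda_s$ is cut out there by functions $F_1,\dots,F_m$ with uniformly independent differentials and uniform $C^k$ bounds. Since $\Lambda_s$ is uniformly totally real, the forms $d^cF_i$ restrict to a uniformly nondegenerate coframe on it. Write
\[
-\hat\alpha_s=\sum_i u_i\,d^cF_i|_{\Lambda_s}.
\]
Extend each $u_i$ to be constant in the vertical directions of the graph, and put $\varphi_B=\sum_iu_iF_i$. If $B$ misses $\Lambda_s$, put $\varphi_B=0$. Define
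\[
\varphi_s=\sum_B\chi_B\varphi_B .
\]
Every $\varphi_B$ vanishes on $\Lambda_s$, so the derivatives of $\chi_B$ do not contribute to $d^c\varphi_s$ there. Hence $d^c\varphi_s|_{\Lambda_s}=-\hat\alpha_s$.

Undoing the rescaling costs only a fixed power of $\dist(\cdot,N)$ for each order of derivative. So \eqref{small} holds with $\varphi_s$ on $X\setminus N$ in place of $\hat\alpha_s$ on $\Lambda_s$. Thus $\varphi_s$ extends smoothly to $X$, vanishes to infinite order on $N$, and tends smoothly to zero. This proves (1). For small $s$, the closed $(1,1)$-form $\om_s=\om+dd^c\varphi_s$ is positive, and
\[
\om_s|_{\Lambda_s}=d\hat\alpha_s-d\hat\alpha_s=0 .
\]

\subsection{Finishing the proof}
Let $T_s$ be the multiplicity one current carried by $\Lambda_s$, oriented by $\re\Om$. It is obtained from the cycle $j_s(S)$ by a compactly supported homotopy. So it is an integral cycle homologous to $L_1+L_2$. We have shown that it is special Lagrangian for $(\om_s,\Om)$. As $s\to0$ it converges smoothly to $L_1+L_2$ away from $N$, and \eqref{area} gives convergence as currents. This proves (2).

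The support of $T_s$ is $\Lambda_s\cup K$, and $\Lambda_s$ is a connected embedded submanifold. Let $y_0\in K$. The function $a$ vanishes to infinite order at $y_0$. By Lemma \ref{geometry}(1), the dilations of $\Lambda_s$ about $y_0$ converge smoothly, away from $T_{y_0}N$, to $T_{y_0}L_1\cup T_{y_0}L_2$ with multiplicity one. The Lipschitz bounds in the two charts prevent mass from concentrating on $T_{y_0}N$. So the tangent cone is $T_{y_0}L_1+T_{y_0}L_2$. These planes are distinct, so $y_0$ is singular. This proves (3).

Finally, let $y_0$ be a boundary point of $K$ in $N$, and suppose $T_s$ were immersed near $y_0$. It would then be the sum of two smooth sheets tangent to $T_{y_0}L_1$ and $T_{y_0}L_2$. Fix disjoint open neighborhoods of these two planes. Near $y_0$, every tangent plane of $\Lambda_s$ would lie in one of them.

Take $\e$ small, and then take $y_1\in N\setminus K$ sufficiently close to $y_0$. The annulus $\iota'(\{y=y_1,\ \rho\le\e\})$ is connected and lies near $y_0$. On one of its boundary circles the tangent planes of $\Lambda_s$ lie in the first neighborhood, and on the other they lie in the second. This contradiction proves (4). \qed

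\section{Proof of Theorem \ref{quintic}, Theorem \ref{torus} and Corollary \ref{gtwo}}
\subsection{Proof of Theorem \ref{quintic}}
Write $X=\{\xi_0^5+\dots+\xi_4^5=0\}$. Let $\Om$ be the Poincar\'e residue form, normalized to have real coefficients in the affine charts. The Ricci-flat K\"ahler form in a given class exists and is unique \cite{Y}. Hence complex conjugation sends $\om$ to $-\om$, and it sends $\Om$ to $\overline\Om$. Its fixed locus $L_1=X\cap\R\mathbb P^4$ is therefore special Lagrangian when oriented by $\re\Om$. Taking fifth powers of the coordinates is a homeomorphism from $L_1$ onto a real projective hyperplane, so $L_1$ is connected.

Let $\zeta=e^{2\pi i/5}$ and $\Gamma=\operatorname{diag}(\zeta,\zeta^{-1},1,1,1)$. This map preserves the defining polynomial and has determinant one. So it preserves $\om$ and $\Om$, and $L_2=\Gamma L_1$ is special Lagrangian.

A real point $[\xi]\in X$ lies in $L_2$ exactly when $\xi$ is an eigenvector of $\Gamma^2$. The eigenvalues $\zeta^2,\zeta^{-2},1$ are distinct, and the first two eigenlines are not points of $X$. Thus
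\[
N=L_1\cap L_2=L_1\cap\{\xi_0=\xi_1=0\}.
\]
This is a smooth curve homeomorphic to $\R\mathbb P^1$, hence a circle. Along it,
\[
TL_1=\R\oplus\R\oplus TN,\qquad TL_2=\zeta\R\oplus\zeta^{-1}\R\oplus TN,
\]
so the intersection is clean. The complement of a Cantor set in a circle has infinitely many components. Theorem \ref{main} applies. \qed

\subsection{Proof of Theorem \ref{torus}}
Let $L_1$ and $L_2$ be the images in $X$ of
\[
\R^m\qquad\text{and}\qquad(1+2i)\R\oplus(1-2i)\R\oplus\R^{m-2}.
\]
Both are embedded special Lagrangian tori, since $(1+2i)(1-2i)=5$ is real. In $\C/(\Z+i\Z)$, a circle of slope $\pm2$ meets the horizontal circle in two points. So $L_1$ and $L_2$ meet cleanly in four parallel $(m-2)$-tori, one of which contains $K$. Hence $N\setminus K$ has at least three components, and Theorem \ref{main} applies. \qed

\subsection{Proof of Corollary \ref{gtwo}}
Take $\om_s$ and $T_s$ from Theorem \ref{quintic}, and let $x_0$ be the coordinate on $S^1$. The forms
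\[
\phi_s=dx_0\wedge\om_s+\re\Om,\qquad \phi_s'=dx_0\wedge\om_s+\im\Om
\]
are closed. Choose the positive function $\kappa_s$ so that $(\kappa_s\om_s,\Om)$ is an $SU(3)$-structure, and let $g_s$ be its metric. Since
\[
dx_0\wedge\om_s=(\kappa_s^{-1}dx_0)\wedge(\kappa_s\om_s),
\]
both forms are $G_2$-structures with metric $\kappa_s^{-2}dx_0^2+g_s$. As $s\to0$ they converge smoothly to product $G_2$-structures. These are torsion-free because $\om$ is Ricci-flat.

The form $\re\Om$ calibrates $T_s$ in $g_s$. So $\phi_s$ calibrates $\{0\}\times T_s$, and this cycle is associative. The form $\phi_s'$ vanishes on the regular set of $S^1\times T_s$, so that cycle is coassociative with a suitable orientation \cite{HL}. Their singular sets are $\{0\}\times K$ and $S^1\times K$. \qed

\end{document}
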